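\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}

\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{remark}[theorem]{REMARK}
\newtheorem{proposition}[theorem]{PROPOSITION}

\begin{document}

\title{Global solutions of Vlasov--Poisson type systems without conservation of energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the large data theory of the three-dimensional Vlasov--Poisson system does not require a conserved energy. We allow several species and arbitrary kernels with $\abs{K(x)}+\abs{x}\abs{\nabla K(x)}\lesssim\abs{x}^{-2}$. The forces need not derive from a potential or obey the law of action and reaction. Our first result is that velocity moments of any order $k>2$ propagate and that classical solutions are global, in the presence of a non-uniform external magnetic field. Our second result concerns compactly supported data with no magnetic field. The force field then stays bounded uniformly in time, so that velocities grow at most linearly, and this rate is attained in our class. The second result extends to singularities $\abs{x}^{-\alpha}$ with $\alpha<9/4$. The only conserved quantities used are the mass and the phase space volume.
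\end{abstract}

\section{Introduction}

This paper deals with the Cauchy problem for the following system of Vlasov equations:
\begin{equation}\label{sys:V}\tag{V}
\left\{
\begin{aligned}
&\partial_t f_a+v\cdot\nabla_x f_a+(E_a+v\wedge B_a)\cdot\nabla_v f_a=0,\\
&f_a(0,x,v)=f_a^{in}(x,v)\geq0,
\end{aligned}
\right.
\qquad a=1,\dots,n.
\end{equation}
Here $f_a(t,x,v)$ is the density of the species $a$ in the phase space $\R^3\times\R^3$, and $B_a(t,x)$ is a given magnetic field which includes the charge to mass ratio. The self-consistent force is
\begin{equation}\label{def:E}
E_a=\sum_{b=1}^nK_{ab}\ast\rho_b,\qquad\rho_b(t,x)=\int_{\R^3}f_b(t,x,v)\,dv.
\end{equation}
On the kernels $K_{ab}\in C^1(\R^3\setminus\{0\};\R^3)$ we impose a size condition and nothing else:
\begin{equation}\label{hyp:K}\tag{$\mathrm K_\alpha$}
\abs{K_{ab}(x)}+\abs{x}\abs{\nabla K_{ab}(x)}\leq A\left(\abs{x}^{-\alpha}+\abs{x}^{-2}\right).
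\end{equation}
We always take $2\leq\alpha<3$. When $\alpha=2$ we say that the kernels are \emph{of Coulomb type}.

The choice $n=1$, $K=\pm x/\abs{x}^3$ gives the Vlasov--Poisson systems of plasma physics and of stellar dynamics. They conserve an energy which controls the second velocity moment. Most systems of Coulomb type have no such invariant. One example is $K_{ab}=c_{ab}\,x/\abs{x}^3$ with a general matrix $(c_{ab})$, as in the models with negative masses of \cite{MRMC18}. Another is $K=\mathsf m^{-1}x/\abs{x}^3$, which describes charges with an indefinite effective mass tensor $\mathsf m$. Effective forces that violate the law of action and reaction also occur in dusty plasmas \cite{I15}. Finally, classes of kernels defined only through their size are customary in the theory of mean-field limits \cite{HJ15,DJ26}, where convergence is proved for as long as the limit equation has a regular enough solution.

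Let us recall what is known for Vlasov--Poisson in dimension three; a detailed account is given in \cite{R07}. A classical solution can be continued as long as its velocity support is bounded \cite{B77}, and small data lead to global solutions \cite{BD85}. Large data were treated by Pfaffelmoser \cite{P92}, whose analysis of the characteristics was simplified by Schaeffer \cite{S91}, and by Lions and Perthame \cite{LP91}, who propagated velocity moments of order $k>3$. Pallard \cite{P12} lowered this threshold to $k>2$. His theorem was extended to uniform time-dependent magnetic fields by Rege \cite{R23}, and fields that also depend on position are considered in \cite{BGIJ25}. All these large data proofs start from the bound on the kinetic energy. Solutions of infinite energy have been constructed as well \cite{Pe96,C99}, with the help of the pseudo-conformal identity, which is again specific to the Poisson kernel.

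For a general kernel, the standard estimate bounds the field by the mass and the supremum of the density. If $P(t)$ is the radius of the velocity support, a singularity $\abs{x}^{-\alpha}$ then gives $P'\lesssim P^\alpha$. This closes for $\alpha\leq1$, a full power away from the Coulomb case. As far as we know, it has remained open whether the theorems of Pfaffelmoser and of Lions and Perthame hold without the energy.

Our first main result answers this question positively, for all kernels of Coulomb type. As in \cite{S91,P12}, we integrate the force along a characteristic and use the fact that two particles with a large relative velocity stay close only briefly. As in \cite{R23}, the magnetic field is handled by working on time intervals over which it has little effect. The difference is that each dyadic range of velocities gets its own time step. The resulting bound is linear, up to one logarithm, in the $k$-th root of the moment of order $k$. This is just enough to exclude blow-up without any information on lower moments.

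We then turn to large times. In the repulsive case the decay of the field leads to sublinear bounds on $P(t)$, see \cite{R98,CL18}. In the gravitational case, the published bounds that we know of have the form $t\log^\gamma t$ and go back to Horst \cite{H93}. Our second main result is that, for compactly supported data, no magnetic field and any kernels satisfying \eqref{hyp:K} with $\alpha<9/4$, the force is bounded uniformly in time. In particular $P(t)\lesssim1+t$, and a self-propelled cluster shows that no better rate holds in this class. The proof is independent of the first one, so it also gives a short proof of Pfaffelmoser's theorem. We follow backwards all the characteristics issued from a small ball. They disperse like free particles, as in \cite{BD85}, until the tidal force has had a definite effect on them. This dispersion in turn shows that few of them can meet enough mass for that to happen. The device of discarding trajectories along which a pointwise substitute for the gradient has a large integral is borrowed from Crippa and De Lellis \cite{CDL08}. Short time dispersion estimates in rough force fields were used for Vlasov--Poisson by Salort \cite{S09}.

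Some questions are not answered here. Both proofs use that the particles move in the whole space, and we do not know whether the periodic problem is globally well posed without an energy. For $\alpha>2$ we construct bounded weak solutions but claim neither uniqueness nor regularity. We have no reason to think that $9/4$ is optimal. Some restriction is needed, because the attractive Manev force ($\alpha=3$) produces singularities \cite{BDIV97}.

\textbf{Outline of the paper:} Notation and an inequality on the kernels are collected below, and the theorems are stated in Section~\ref{sec:results}. Section~\ref{sec:global} contains the moment estimate and the proofs of uniqueness and regularity. Section~\ref{sec:uniform} contains the bounds that are uniform in time. The routine compactness argument is placed in the appendix.

\subsection{Preliminaries}\label{sec:prelim}

We write $f=\sum_af_a$, $\rho=\sum_a\rho_a$ and
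\begin{equation*}
M=\sum_a\norm{f_a^{in}}_1,\qquad F=\sum_a\norm{f_a^{in}}_\infty,\qquad M_k(T)=\sup_{0\leq t\leq T}\iint\abs{v}^kf(t,x,v)\,dxdv.
\end{equation*}
A \emph{weak solution} is a family of nonnegative functions $f_a\in L^\infty(\R_+;L^1\cap L^\infty)$, weakly-$\ast$ continuous in time, which satisfies \eqref{sys:V} in the sense of distributions. The product $E_af_a$ is locally integrable because $K_{ab}\in L^1+L^\infty$.

The a priori estimates are proved for a regularized problem. Let $\chi$ be smooth, with $0\leq\chi\leq1$, $\abs{\nabla\chi}\leq2$, $\chi(x)=0$ for $\abs{x}\leq1$ and $\chi(x)=1$ for $\abs{x}\geq2$. For $\varepsilon>0$ we replace $K_{ab}$ by $K^\varepsilon_{ab}=\chi(\cdot/\varepsilon)K_{ab}$, we mollify $B_a$ in $x$, and we restrict the data to $\abs{v}\leq1/\varepsilon$. The new kernels are bounded and Lipschitz. They satisfy \eqref{hyp:K} with the constant $5A$, which we rename $A$. The usual fixed point argument \cite{D79} provides a global solution, which we call a \emph{regularized solution}. We drop the index $\varepsilon$, and no constant $C$ depends on it.

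The characteristics of the species $a$ are the solutions of
\begin{equation}\label{def:char}
\dot X=V,\qquad\dot V=E_a(t,X)+V\wedge B_a(t,X).
\end{equation}
Their flow preserves the Lebesgue measure and transports $f_a$. Hence
\begin{equation}\label{eq:cons}
\norm{f(t)}_1\leq M,\qquad\norm{f(t)}_\infty\leq F.
\end{equation}
Following \cite{P12}, we measure the impulse of the force by
\begin{equation}\label{def:Q}
Q(T,\delta)=\sup\int_J\abs{E_a(s,X(s))}\,ds.
\end{equation}
The supremum is over all species $a$, all their characteristics, and all intervals $J\subset[0,T]$ of length at most $\delta$. The magnetic force does no work, so the speed $\abs{V}$ varies by at most $Q(T,\delta)$ on such an interval.

\begin{lemma}\label{lem:kernel}
Let $K$ satisfy \eqref{hyp:K}, let $\eta>0$ and set
\begin{equation*}
g_\eta(y)=\frac{\abs{y}^{-\alpha}+\abs{y}^{-2}}{\abs{y}+\eta}.
\end{equation*}
Then for all $y,y'\neq0$,
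\begin{equation}\label{ineq:kernel}
\abs{K(y)-K(y')}\leq32A\,(\abs{y-y'}+\eta)\,\big(g_\eta(y)+g_\eta(y')\big).
\end{equation}
\end{lemma}
\begin{proof}
We may assume $\abs{y}\leq\abs{y'}$. If $\abs{y}\geq\max(\eta,2\abs{y-y'})$, the segment $[y,y']$ stays at distance at least $\abs{y}/2$ from the origin. On this segment $\abs{\nabla K}\leq2^{\alpha+2}Ag_\eta(y)$, which gives the result. In the opposite case $\abs{y}+\eta\leq2(\abs{y-y'}+\eta)$, and we use $\abs{K(y)}+\abs{K(y')}\leq2A(\abs{y}+\eta)g_\eta(y)$.
\end{proof}

\section{Results}\label{sec:results}

\subsection{Propagation of moments and global well-posedness}

\begin{theorem}\label{theo:moments}
Let the kernels be of Coulomb type and let $k>2$. Assume that $0\leq f_a^{in}\in L^1\cap L^\infty(\R^6)$, that $M_k(0)<\infty$, and that $B_a\in L^\infty([0,T]\times\R^3)$ for all $T>0$. Then \eqref{sys:V} has a global weak solution such that, for all $T>0$,
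\begin{equation}\label{ineq:moments}
M_k(T)\leq\exp\big(\exp(C(1+T))\big).
\end{equation}
The constant $C$ depends only on $A,k,M,F,M_k(0)$ and $\max_a\norm{B_a}_{L^\infty([0,T]\times\R^3)}$.
\end{theorem}

The theorem will be deduced from the following inequality for regularized solutions.

\medskip
\noindent\textbf{Main estimate.} With $H(T)=4+M_k(T)^{1/k}$, we have for all $T,\delta>0$
\begin{equation}\label{ineq:main}
Q(T,\delta)\leq CH(T)\left(\delta^{1/2}+\delta\log H(T)\right).
\end{equation}

Since \eqref{ineq:main} controls every characteristic, it also controls the velocity support. This leads to the analogue of Pfaffelmoser's theorem.

\begin{theorem}\label{theo:classical}
Let the kernels be of Coulomb type. Assume that the functions $0\leq f_a^{in}\in L^1\cap L^\infty(\R^6)$ vanish for $\abs{v}>R$, and that $B_a\in L^\infty([0,T];W^{1,\infty}(\R^3))$ for all $T>0$. Then \eqref{sys:V} has exactly one global weak solution whose velocity support is bounded on bounded time intervals.

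If moreover $f_a^{in}\in C^1_c(\R^6)$ and $B_a,\nabla_xB_a$ are continuous, this solution belongs to $C^1(\R_+\times\R^6)$.
\end{theorem}

\subsection{Bounds that are uniform in time}

\begin{theorem}\label{theo:uniform}
Let the kernels satisfy \eqref{hyp:K} with $2<\alpha<9/4$, and let $B_a=0$. Assume that the functions $f_a^{in}\geq0$ are bounded and supported in $\{\abs{x}\leq R,\ \abs{v}\leq R\}$. Then there are a global weak solution of \eqref{sys:V} and a constant $C=C(A,\alpha,M,F,R)$ such that, for all $t\geq0$,
\begin{gather}
\int_{\abs{x-x_0}\leq r}\rho(t,x)\,dx\leq Cr^{9-3\alpha}\qquad(x_0\in\R^3,\ 0<r\leq1),\label{ineq:morrey}\\
\max_a\norm{E_a(t)}_\infty\leq C,\qquad f(t,x,v)=0\ \text{ for }\abs{v}>R+Ct.\label{ineq:linear}
\end{gather}
\end{theorem}

\begin{remark}
Kernels of Coulomb type satisfy \eqref{hyp:K} for every $\alpha>2$. For them the solution is the one given by Theorem~\ref{theo:classical}, and \eqref{ineq:morrey} holds with any exponent smaller than $3$.
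\end{remark}

\begin{remark}[The bounds \eqref{ineq:linear} are optimal]\label{rem:sharp}
Let $f_*\in C_c^1$ be a steady state of mass $M>0$ for the gravitational kernel $-x/\abs{x}^3$, for instance a polytrope \cite{R07}. Let $e$ be a unit vector, and let $\varphi\in C_c^\infty(\R^3)$ satisfy $\varphi(x-y)=1$ for all $x,y$ in the spatial support of $f_*$. The kernel $K=-x/\abs{x}^3+\varphi(x)e$ is of Coulomb type, and it adds the constant force $Me$ on this support. Therefore
\begin{equation*}
f(t,x,v)=f_*\left(x-\tfrac12t^2Me,\ v-tMe\right)
\end{equation*}
is a classical solution. Its field does not decay, its velocities grow linearly and its kinetic energy is unbounded.
\end{remark}

\section{Global existence}\label{sec:global}

In this section $\alpha=2$. We fix $T>0$ and write $\beta=\max_a\norm{B_a}_{L^\infty([0,T]\times\R^3)}$.

\subsection{Proof of the main estimate}

In this subsection $C$ depends only on $A,k,M,F,\beta$, and $H=H(T)$. Let $\delta_1\in(0,1]$, to be chosen at the end, and set
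\begin{equation}\label{def:q}
q=\sup_{0<\delta\leq\delta_1}\delta^{-1/2}Q(T,\delta).
\end{equation}
This number is finite because the regularized field is bounded.

\begin{proposition}\label{prop:Q}
There is a constant $C_1\geq1$, independent of $\delta_1$, such that
\begin{equation}\label{ineq:Q}
Q(T,\delta)\leq C_1\left(H\delta^{1/2}+q\,\delta\log H\right)\qquad\text{for }0<\delta\leq\delta_1.
\end{equation}
\end{proposition}

Fix a characteristic $(X_*,V_*)$ of any species and an interval $J\subset[0,T]$ of length $\delta\in(0,\delta_1]$. By \eqref{hyp:K}, it is enough to bound
\begin{equation*}
I=\int_J\iint\frac{f(s,x,v)}{\abs{x-X_*(s)}^2}\,dxdvds
\end{equation*}
by the right-hand side of \eqref{ineq:Q}. Put $\mu(s,v)=\min(\abs{v},\abs{v-V_*(s)})$. We split $J\times\R^6$ into the set $\{\mu<1\}$ and the sets
\begin{equation*}
\Omega_{u,U}=\{u\leq\mu<2u,\ U\leq\abs{v}<2U\},
\end{equation*}
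where $u$ and $U$ are powers of $2$ with $1\leq u\leq U$. We also need the enlarged sets and their average masses,
\begin{equation*}
\widetilde\Omega_{u,U}=\{u/2\leq\mu\leq4u,\ U/2\leq\abs{v}\leq4U\},\qquad m_{u,U}=\frac1\delta\iiint_{\widetilde\Omega_{u,U}}f\,dxdvds.
\end{equation*}
A given point is compatible with at most four values of $u$ and four values of $U$. Therefore
\begin{equation}\label{ineq:masses}
\sum_{u,U}m_{u,U}\leq16M,\qquad\sum_um_{u,U}\leq C(H/U)^k.
\end{equation}

To each pair $(u,U)$ we attach a subdivision of $J$ into $N$ intervals of length $d=\delta/N$, where
\begin{equation}\label{def:N}
N=1+\left\lfloor\delta\left(\frac{32q}{u}\right)^2+64\beta\delta\,\frac Uu\right\rfloor.
\end{equation}
With \eqref{def:q}, this choice ensures that
\begin{equation}\label{ineq:step}
Q(T,d)\leq\frac u{32},\qquad\beta d\leq\frac u{64U}.
\end{equation}

\begin{lemma}\label{lem:passage}
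Let $J'$ be an interval of this subdivision. Let $(X,V)$ be a characteristic of any species such that $(s_1,X(s_1),V(s_1))\in\Omega_{u,U}$ for some $s_1\in J'$. Then $(s,X(s),V(s))\in\widetilde\Omega_{u,U}$ for all $s\in J'$, and for every $\ell>0$
\begin{equation}\label{ineq:passage}
\int_{J'}\frac{\mathbf 1_{\{\abs{X(s)-X_*(s)}>\ell\}}}{\abs{X(s)-X_*(s)}^2}\,ds\leq\frac8{u\ell}.
\end{equation}
\end{lemma}
\begin{proof}
Write $W=V-V_*$ and $w=\abs{W(s_1)}\geq u$. On $J'$ each of the two speeds varies by at most $u/32$, so $\abs{V}+\abs{V_*}\leq4U+w+u/16$ there. From \eqref{def:char} and \eqref{ineq:step} we get
\begin{equation}\label{ineq:W}
\abs{W(s)-W(s_1)}\leq\frac u{16}+\frac u{64U}\left(4U+w+\frac u{16}\right)\leq\frac w4\qquad(s\in J').
\end{equation}
Thus $\abs{W}$ and $\abs{V}$ both remain between $3/4$ and $5/4$ times their values at $s_1$. This proves the first claim.

Next let $y(s)=(X(s)-X_*(s))\cdot W(s_1)/w$. By \eqref{ineq:W}, $y'\geq3w/4\geq u/2$ on $J'$. The integrand in \eqref{ineq:passage} is at most $\max(\ell,\abs{y(s)})^{-2}$, and $\int_\R\max(\ell,\abs{y})^{-2}dy=4/\ell$.
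\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Q}]
The part of $f$ carried by $\{\mu<1\}$ has a spatial density bounded by $CF$ and a mass at most $M$. Its contribution to $I$ is at most $C\delta$.

Let $I_{u,U}$ be the contribution of $\Omega_{u,U}$, and let $\ell>0$. At each time the velocities in $\Omega_{u,U}$ lie in two balls of radius $2u$. So the region $\abs{x-X_*(s)}\leq\ell$ contributes at most $C\delta u^3\ell$. In the complementary region we integrate along the characteristics of each species, one interval $J'$ at a time. By Lemma~\ref{lem:passage}, the characteristics that visit $\Omega_{u,U}$ during $J'$ have total mass at most
\begin{equation*}
\frac1d\int_{J'}\iint\mathbf 1_{\widetilde\Omega_{u,U}}f\,dxdvds,
\end{equation*}
and each of them satisfies \eqref{ineq:passage}. These bounds on the masses add up to $Nm_{u,U}$. Hence
\begin{equation*}
I_{u,U}\leq C\delta u^3\ell+\frac{8Nm_{u,U}}{u\ell}.
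\end{equation*}
We take the infimum over $\ell$ and use \eqref{def:N}, together with $\delta\leq1$ and $u\leq U$:
\begin{equation}\label{ineq:IuU}
I_{u,U}\leq Cu\,(\delta Nm_{u,U})^{1/2}\leq Cm_{u,U}^{1/2}\left((uU\delta)^{1/2}+q\delta\right).
\end{equation}

It remains to sum. By \eqref{ineq:masses} and because $k>2$,
\begin{equation*}
\sum_U\sum_{u\leq U}(uU)^{1/2}m_{u,U}^{1/2}\leq C\sum_UU\min\left(1,(H/U)^{k/2}\right)\leq CH.
\end{equation*}
There are at most $C(\log H)^2$ pairs with $U\leq H$, and there are $1+\log_2U$ values of $u$ for each $U$. The Cauchy--Schwarz inequality and \eqref{ineq:masses} then give
\begin{equation*}
\sum_{u,U}m_{u,U}^{1/2}\leq C\log H+C\sum_{U>H}(1+\log_2U)^{1/2}(H/U)^{k/2}\leq C\log H.
\end{equation*}
Inserting these two bounds in \eqref{ineq:IuU} yields \eqref{ineq:Q}.
\end{proof}

We now choose $\delta_1=(2C_1\log H)^{-2}$. Dividing \eqref{ineq:Q} by $\delta^{1/2}$ gives $q\leq C_1H+q/2$, that is, $q\leq2C_1H$. This proves \eqref{ineq:main} for $\delta\leq\delta_1$. An interval of length $\delta>\delta_1$ is a union of at most $2\delta/\delta_1$ intervals of length at most $\delta_1$, so
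\begin{equation*}
Q(T,\delta)\leq2q\,\delta\,\delta_1^{-1/2}\leq8C_1^2\,\delta H\log H.
\end{equation*}
The main estimate \eqref{ineq:main} is proved.

\subsection{Proof of Theorem~\ref{theo:moments}}

Consider a regularized solution. Minkowski's inequality along the characteristics gives
\begin{equation}\label{ineq:H}
H(t)\leq H(t')+M^{1/k}Q(t,t-t')\qquad(0\leq t'<t\leq T).
\end{equation}
In particular the nondecreasing function $H$ is continuous. Suppose that $H(t)=2H(t')$. We apply \eqref{ineq:main} on $[0,t]$ and divide \eqref{ineq:H} by $H(t)$ to find
\begin{equation*}
1\leq C\left((t-t')^{1/2}+(t-t')\log H(t)\right).
\end{equation*}
Since $\log H(t)\geq1$, this forces $t-t'\geq c/\log H(t)$ with $c>0$.

Let $t_j$ be the first time at which $H=2^jH(0)$. As long as $t_{j+1}\leq T$ we have $t_{j+1}-t_j\geq c'/(j+1)$, where $c'>0$ also depends on an upper bound for $M_k(0)$. So $t_j\leq T$ implies $c'\log(j+1)\leq T$, and
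\begin{equation*}
H(T)\leq2^{\exp(T/c')}H(0).
\end{equation*}
This is \eqref{ineq:moments}, uniformly in $\varepsilon$. The appendix shows how to let $\varepsilon\to0$. \qed

\subsection{Proof of Theorem~\ref{theo:classical}}

From here on, constants may also depend on $T$, on the data and on the solutions considered. Once the velocity support is controlled, the arguments are the classical ones \cite{B77,R07}. We include them to check that they use nothing beyond \eqref{hyp:K}.

\medskip
\noindent\emph{Existence.} Take $k=3$. The bound on $H(T)$ and \eqref{ineq:main} show that $Q(T,T)\leq C$ uniformly in $\varepsilon$. On $[0,T]$ the regularized solutions vanish for $\abs{v}>R+C$, and so does their limit.

\medskip
\noindent\emph{Uniqueness.} For $h\in L^1\cap L^\infty(\R^3)$, splitting the integral at the radii $\min(\eta,1)$ and $1$ gives
\begin{equation}\label{ineq:log}
\norm{g_\eta\ast h}_\infty\leq C\left(\norm{h}_1+\norm{h}_\infty\right)\left(1+\log_+(1/\eta)\right).
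\end{equation}
Let $(f_a)$ and $(f_a')$ be two solutions with bounded velocity support on $[0,T]$. Their densities are bounded. By \eqref{ineq:log} and Lemma~\ref{lem:kernel}, their fields are bounded and admit the modulus of continuity $C\omega$ in $x$, where $\omega(r)=r(1+\log_+(1/r))$. The characteristics $Z_a=(X_a,V_a)$ and $Z'_a=(X'_a,V'_a)$ issued from $z=(x,v)$ are therefore unique. By the superposition principle \cite[Theorem 8.2.1]{AGS08}, a nonnegative solution of finite mass of a continuity equation with integrable flux is carried by integral curves. So $f_a(t)$ and $f'_a(t)$ are the images of $f_a^{in}$ by the two flows. Define the finite quantity
\begin{equation*}
\Delta(t)=\max_a\sup_{x\in\R^3,\,\abs{v}\leq R}\abs{Z_a(t,z)-Z_a'(t,z)}.
\end{equation*}
Omitting the time variable, we have
\begin{equation*}
E_a(X_a(z))-E_a'(X_a'(z))=\sum_b\int\Big[K_{ab}\big(X_a(z)-X_b(\zeta)\big)-K_{ab}\big(X'_a(z)-X'_b(\zeta)\big)\Big]f_b^{in}(\zeta)\,d\zeta.
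\end{equation*}
Lemma~\ref{lem:kernel} with $\eta=\Delta(t)$ and \eqref{ineq:log} bound this difference by $C\omega(\Delta(t))$. The magnetic forces differ by at most $C\Delta(t)$, because the speeds are bounded. Thus $\Delta(t)\leq C\int_0^t\omega(\Delta(s))\,ds$, and Osgood's lemma gives $\Delta=0$.

\medskip
\noindent\emph{Regularity.} Let $f_a^{in}\in C_c^1$. For a regularized solution with $\varepsilon<1/R$, the function $\lambda(t)=\max_a\norm{\nabla E_a(t)}_\infty$ is bounded. Since the velocity support is bounded uniformly in $\varepsilon$, the Lipschitz estimate for the flow gives
\begin{equation*}
\Lambda(t):=1+\sum_a\left(\norm{\nabla_{x,v}f_a(t)}_\infty+\norm{\nabla\rho_a(t)}_\infty\right)\leq C\exp\left(C\int_0^t\lambda(s)\,ds\right).
\end{equation*}
For $0<r\leq1$ we split $K_{ab}^\varepsilon=\chi(\cdot/r)K_{ab}^\varepsilon+(1-\chi(\cdot/r))K_{ab}^\varepsilon$. We differentiate the kernel in the first term and the density in the second, which gives $\lambda\leq C(1+\log(1/r)+r\Lambda)$. With $r=1/\Lambda$ we obtain $\lambda(t)\leq C+C\int_0^t\lambda$. Hence $\lambda$ and $\Lambda$ are bounded on $[0,T]$ uniformly in $\varepsilon$.

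The limit $f_a$ is then compactly supported, uniformly Lipschitz in $(x,v)$ and weakly continuous in time. So $f_a$ and $E_a$ are continuous. By Lemma~\ref{lem:kernel} and \eqref{ineq:log}, $\nabla E_a=\sum_bK_{ab}\ast\nabla\rho_b$ is bounded and equicontinuous in $x$, so it is jointly continuous too. The flow is therefore of class $C^1$, and so is $f_a$. \qed

\section{Proof of the uniform bounds}\label{sec:uniform}

We consider a regularized solution under the assumptions of Theorem~\ref{theo:uniform}. In this section $C$ depends only on $A,\alpha,M,F,R$, and in particular not on time. Put $\sigma=\alpha-2\in(0,1/4)$. For $T>0$, let $D$ be the smallest number in $[1,\infty)$ such that
\begin{equation}\label{def:D}
\int_{\abs{x-x_0}\leq r}\rho(t,x)\,dx\leq Dr^{3-3\sigma}\qquad(0\leq t\leq T,\ x_0\in\R^3,\ 0<r\leq1).
\end{equation}
It exists because the density of a regularized solution is bounded on $[0,T]$. We will show that $D\leq CD^{1/2}$.

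We decompose the convolutions into dyadic shells and use $0<4\sigma<1$. For $t\leq T$ and $0<\eta\leq1$, this gives
\begin{align}
\norm{E_a(t)}_\infty&\leq C+CD\sum_{j\geq0}2^{-j(1-4\sigma)}\leq CD,\label{ineq:ED}\\
\norm{g_\eta\ast\rho(t)}_\infty&\leq C+CD\sum_{j\geq0}\frac{2^{-j(1-4\sigma)}}{2^{-j}+\eta}\leq CD\eta^{-4\sigma}.\label{ineq:gD}
\end{align}

\subsection{A dispersion estimate for stopped characteristics}

Fix a species $a$, a time $t\in(0,T]$, a point $x_0$ and a radius $\eta\in(0,1]$. For $z=(x,v)$, let $Y_z(s)$ be the position at time $t-s$ of the characteristic which passes through $z$ at time $t$. Thus
\begin{equation*}
Y_z''(s)=E_a(t-s,Y_z(s)),\qquad Y_z(0)=x,\qquad Y_z'(0)=-v.
\end{equation*}
We introduce the set
\begin{equation*}
S=\left\{z=(x,v):\abs{x-x_0}\leq\eta,\ \abs{Y_z(t)}\leq R\right\}.
\end{equation*}
Because the data vanish for $\abs{x}>R$, its Lebesgue measure $\abs{S}$ satisfies
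\begin{equation}\label{ineq:S}
\int_{\abs{x-x_0}\leq\eta}\rho_a(t,x)\,dx\leq F\abs{S}.
\end{equation}

Let $L=\max(1,(256AM)^{1/3})$. The tidal force due to nearby matter is measured by
\begin{equation*}
G_s(y)=32A\int_{\abs{y-y'}\leq L(1+s)}g_\eta(y-y')\,\rho(t-s,y')\,dy',\qquad0\leq s\leq t.
\end{equation*}
Since $g_\eta(y)\leq2\abs{y}^{-3}$ for $\abs{y}\geq1$, Lemma~\ref{lem:kernel} and the choice of $L$ give
\begin{equation}\label{ineq:tidal}
\abs{E_a(t-s,y)-E_a(t-s,y')}\leq(\abs{y-y'}+\eta)\left(G_s(y)+G_s(y')+\frac1{2(1+s)^3}\right).
\end{equation}
The integral of $g_\eta$ over the unit ball is at most $C\eta^{-\sigma}$. Together with \eqref{eq:cons} and \eqref{ineq:gD}, this yields
\begin{equation}\label{ineq:G}
\norm{G_s}_1\leq C\eta^{-\sigma}\log(2+s),\qquad\norm{G_s}_\infty\leq C_2D\eta^{-4\sigma},
\end{equation}
where we may take $C_2\geq1$. Finally we define
\begin{equation*}
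\Theta_z(s)=\int_0^s\tau\,G_\tau(Y_z(\tau))\,d\tau,\qquad S_s=\left\{z\in S:\Theta_z(s)\leq\tfrac18\right\}.
\end{equation*}
The weight $\tau$ is the one in Bargmann's criterion \cite{B52} for the absence of zeros of a solution to a second order equation. It allows us to show that the characteristics in $S_s$ disperse like free particles.

\begin{lemma}\label{lem:disp}
For $0<s\leq t$ and every Borel function $\phi\geq0$ on $\R^3$,
\begin{equation}\label{ineq:disp}
\int_{S_s}\phi(Y_z(s))\,dz\leq\frac{4\pi}3\left(\frac{5\eta}s\right)^3\int_{\R^3}\phi(y)\,dy.
\end{equation}
\end{lemma}
\begin{proof}
Let $z,z'\in S_s$ be such that $Y_z(s)=Y_{z'}(s)$, and put $\xi=Y_z-Y_{z'}$. Then $\abs{\xi(0)}\leq2\eta$ and $\xi(s)=0$. Let $\Xi=\max_{[0,s]}\abs{\xi}$. From \eqref{ineq:tidal} and $\int_0^\infty\tau(1+\tau)^{-3}d\tau=1/2$ we obtain
\begin{equation}\label{ineq:xi}
\int_0^s\tau\abs{\xi''(\tau)}\,d\tau\leq(\Xi+\eta)\left(\Theta_z(s)+\Theta_{z'}(s)+\frac14\right)\leq\frac{\Xi+\eta}2.
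\end{equation}
For $0\leq r\leq s$ we have the representation
\begin{equation*}
\xi(r)=\left(1-\frac rs\right)\xi(0)-\int_0^s\Gamma(r,\tau)\,\xi''(\tau)\,d\tau,\qquad\Gamma(r,\tau)=\frac{\min(r,\tau)\,(s-\max(r,\tau))}s.
\end{equation*}
As $0\leq\Gamma(r,\tau)\leq\tau$, it follows that $\Xi\leq2\eta+(\Xi+\eta)/2$, that is, $\Xi\leq5\eta$. The identity
\begin{equation*}
s\,\xi'(s)=-\xi(0)+\int_0^s\tau\,\xi''(\tau)\,d\tau
\end{equation*}
and \eqref{ineq:xi} now give $\abs{\xi'(s)}\leq5\eta/s$.

The map $z\mapsto(Y_z(s),-Y_z'(s))$ is a measure preserving homeomorphism of $\R^6$. We have just shown that, in the image of $S_s$, the velocities above any given position form a set of diameter at most $5\eta/s$. Fubini's theorem gives \eqref{ineq:disp}.
\end{proof}

\subsection{The mass in a small ball}

\begin{proposition}\label{prop:ball}
For $0<t\leq T$, $x_0\in\R^3$ and $0<\eta\leq1$,
\begin{equation}\label{ineq:ball}
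\int_{\abs{x-x_0}\leq\eta}\rho(t,x)\,dx\leq C\eta^3\left(t^{-3}+D^{1/2}\eta^{-3\sigma}\right).
\end{equation}
\end{proposition}
\begin{proof}
We bound $\abs{S}$ by the right-hand side of \eqref{ineq:ball}. This is enough, since \eqref{ineq:S} also holds with $\norm{f_a^{in}}_\infty$ in place of $F$ and can then be summed over $a$.

Lemma~\ref{lem:disp} with $s=t$ and $\phi=\mathbf 1_{\{\abs{y}\leq R\}}$ gives
\begin{equation*}
\abs{S_t}\leq C\eta^3t^{-3}.
\end{equation*}
To treat $S\setminus S_t$, set
\begin{equation*}
s_0=(8C_2D)^{-1/2}\eta^{2\sigma}\leq1.
\end{equation*}
By \eqref{ineq:G}, we have $\Theta_z(s)\leq1/16$ for every $z$ and every $s\leq\min(s_0,t)$. If $t\leq s_0$, then $S=S_t$ and we are done. Otherwise, let $z\in S\setminus S_t$. The continuous nondecreasing function $\Theta_z$ takes the value $1/8$ at some time in $(s_0,t)$, and $z\in S_s$ up to that time. Consequently
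\begin{equation*}
\frac1{16}\leq\int_{s_0}^ts\,G_s(Y_z(s))\,\mathbf 1_{S_s}(z)\,ds.
\end{equation*}
We integrate in $z$, apply Lemma~\ref{lem:disp} with $\phi=G_s$, and use the first bound in \eqref{ineq:G}:
\begin{equation}\label{ineq:stopped}
\abs{S\setminus S_t}\leq C\eta^3\int_{s_0}^t\frac{\norm{G_s}_1}{s^2}\,ds\leq C\eta^{3-\sigma}\int_{s_0}^\infty\frac{\log(2+s)}{s^2}\,ds\leq\frac{C\eta^{3-\sigma}}{s_0}\leq CD^{1/2}\eta^{3-3\sigma}.
\end{equation}
Adding the two bounds gives \eqref{ineq:ball}.
\end{proof}

\begin{remark}
The dimension enters in \eqref{ineq:stopped}. In dimension four the time integral would be of order $s_0^{-2}$, which is linear in $D$, and the estimate would not close. This agrees with the existence of blow-up for the four-dimensional gravitational system \cite{H82}.
\end{remark}

\subsection{Proof of Theorem~\ref{theo:uniform}}

We first deal with small times. Let $P(t)$ be the radius of the velocity support. By \eqref{eq:cons}, $\norm{\rho(t)}_\infty\leq CP(t)^3$, and so $\norm{E_a(t)}_\infty\leq C(1+P(t)^3)$. Hence there is $t_0>0$, depending only on $A,\alpha,M,F,R$, such that $P\leq R+1$ and $\rho\leq C$ on $[0,t_0]$.

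For $t_0\leq t\leq T$ we use Proposition~\ref{prop:ball}. Comparing with \eqref{def:D}, we find
\begin{equation*}
D\leq C+CD^{1/2}.
\end{equation*}
Since $D$ is finite, $D\leq C$, with a constant independent of $T$ and $\varepsilon$. This is \eqref{ineq:morrey}. The bound on the field follows from \eqref{ineq:ED}, and the bound on the velocities from \eqref{def:char}.

By the appendix, the regularized solutions converge along a subsequence to a weak solution. It inherits \eqref{ineq:morrey} and the bound on the velocity support. Its field is bounded by the computation \eqref{ineq:ED}. \qed

\section*{Appendix}

We justify the passage to the limit. Let $(f_a^\varepsilon)$ be regularized solutions whose second velocity moments are bounded on every bounded time interval, uniformly in $\varepsilon$. This holds in each of the three theorems.

By \eqref{eq:cons} and \eqref{hyp:K}, the fields $E_a^\varepsilon$ are bounded in $L^\infty(\R_+;L^1+L^\infty)$. For every $\phi\in C_c^\infty(\R^6)$, the functions $t\mapsto\iint f_a^\varepsilon(t)\phi$ are therefore locally Lipschitz, uniformly in $\varepsilon$. By Ascoli's theorem and a diagonal argument, there is a sequence $\varepsilon\to0$ along which $f_a^\varepsilon(t)$ converges weakly-$\ast$ in $L^\infty$ for every $t$. The limit $f_a$ is weakly-$\ast$ continuous in time and satisfies $f_a(0)=f_a^{in}$. The moment bound implies that $\rho_a^\varepsilon(t)\to\rho_a(t)$ against continuous compactly supported functions.

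Given $\gamma>0$, we choose continuous compactly supported kernels $\widetilde K_{ab}$ such that $K_{ab}-\widetilde K_{ab}$ and, for small $\varepsilon$, $K^\varepsilon_{ab}-\widetilde K_{ab}$ have norm at most $\gamma$ in $L^1+L^\infty$. The functions $\widetilde K_{ab}\ast\rho_b^\varepsilon$ are uniformly bounded and converge pointwise to $\widetilde K_{ab}\ast\rho_b$. The remainders have norm at most $\gamma M$ in $L^1+L^\infty$ at each time. Hence $E_a^\varepsilon\to E_a$ in $L^1_{loc}(\R_+\times\R^3)$. The mollified magnetic fields converge in the same space, so we can pass to the limit in \eqref{sys:V}. The bounds on the norms, the moments, the supports and the masses of balls are preserved by lower semicontinuity.

\end{document}
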